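\documentclass[10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\err}{\mathrm{err}}

\begin{document}

\title{\bf Nonlinear Filtering at the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rebeschini and van Handel discovered that the nonlinear filter of an ergodic
infinite-dimensional model can lose its stability when the observation noise
is small. We determine what happens in their model at the transition itself.
The filter is stable at the critical noise level, and its memory of the initial
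condition vanishes continuously as this level is approached. Equivalently, the
boundary magnetization of the planar random bond Ising model on the Nishimori
line is continuous at its critical point. The proof shows that any amount of
order at the boundary forces exponential decay of domain walls at the very same
noise level. It replaces correlation inequalities by a crossing theory for
couplings of the observation noise.

\medskip\noindent
{\footnotesize\textbf{Keywords:} filter stability; continuity of phase
transitions; Nishimori line; surface code.}
\end{abstract}

\section{Introduction}

Suppose that a stationary Markov chain $(X_k)$ is seen only through noisy
observations $(Y_k)$. The nonlinear filter is the conditional law of $X_k$
given $Y_1,\ldots,Y_k$. It is called stable if knowledge of $X_0$ ceases to
affect it as $k\to\infty$. In classical models, a sufficiently ergodic chain
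with nondegenerate observations always has a stable filter \cite{vH09}.
Rebeschini and van Handel \cite{RvH} showed that this principle fails in
infinite dimension. In their example the signal is an array of independent
signs indexed by space and time, and the product of each pair of neighbors is
observed with error probability $p$. The filter is unstable for small $p$ and
stable for $p$ near $\frac12$.

Their proof leaves the nature of the transition open. They conjectured that
there is a single critical value, but the more delicate question is what the
filter does there. It could retain a macroscopic amount of information about
its initial condition up to and including the critical point, or this
information could fade away continuously. The answer cannot be read off from
the signal, whose law does not depend on $p$.

The question is of wider interest because the same conditional distribution is
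the random bond Ising model on the Nishimori line \cite{Nis81}. It also governs
synchronization on the square lattice \cite{AMMSS} and optimal decoding of the
surface code \cite{DKLP}. Numerical studies find a continuous transition near
$p=0.1092$ \cite{WDZ}, with a divergent length scale \cite{SH} and nontrivial
boundary exponents \cite{Bdy}. The rigorous tools used for this model are
contour and path estimates at low noise \cite{DKLP,AMMSS,RvH}, and contraction
or comparison with percolation at high noise \cite{RvH,AB20,PW}. None of these
reaches the critical point.

The aim of this paper is to prove that the transition is continuous: the filter
is stable if and only if $p\ge p_c$, and its memory tends to zero as
$p\uparrow p_c$. In the language of the Ising model, this is the continuity of
the magnetization at the free boundary of a half-plane. Its counterparts in
percolation are the theorems of Harris \cite{Har60} and of Barsky, Grimmett and
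Newman \cite{BGN}. We do not prove the corresponding statement for the bulk
magnetization; see section \ref{sec:disc}.

As in \cite{BGN}, we show that long-range order implies a condition in a finite
box, which then persists for nearby $p$. There are two obstacles. First, the
interactions have both signs, so we cannot use the FKG inequality, on which the
standard crossing theory rests \cite{Tas16,KST} (see \cite{BG17} for a
perturbative exception). Second, to learn anything at $p_c$ we may not lower
the noise by any amount in the course of the proof. Thus sprinkling arguments
such as that of \cite{GM90} are unavailable.

The results are stated in section \ref{sec:model}. In section \ref{sec:moves}
we express uncertainty about the signal in terms of couplings of the noise
with itself, and derive a finite-size criterion. The basic device is the
exchange of two samples along their disagreement set, which is familiar from
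\cite{vdB93,She05}. In section \ref{sec:memory} we show that the filter can
remember nothing but a global sign, using the counting argument of Burton and
Keane \cite{BK89}; compare the half-plane result \cite{ADNS} for spin glass
ground states. Section \ref{sec:walls} contains the main step, which shows that
the finite-size criterion holds whenever the filter is unstable. There we
borrow the idea of straight runs from Aizenman and Burchard \cite{AB99}, and
the idea of following the spread of the endpoints of a crossing across scales
from Tassion \cite{Tas16}. The proofs are completed in section
\ref{sec:proof}.

\section{The conditional phase transition}
\label{sec:model}

\subsection{Model and results}

We call points of $\ZZ^2$ \emph{sites} and pairs of neighbors \emph{bonds}.
Let $(X_x)_{x\in\ZZ^2}$ be independent symmetric signs. For each bond
$e=\{x,y\}$ we observe
$$
  Y_e=X_xX_y\xi_e,
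$$
where the signs $\xi_e$ are i.i.d., independent of $X$, and satisfy
$\PP[\xi_e=-1]=p\le\frac12$. Write $x=(v,k)$, with $v$ denoting space and $k$
time. Let $X_k=(X_k^v)_{v\in\ZZ}$ be the $k$th row, and let $Y_k$ consist of
the observations within row $k$ and between rows $k-1$ and $k$. This is the
model of \cite[section 3]{RvH}. The filter is \emph{stable} if
$$
  \EE\big|\PP[X_k\in A|X_0,Y_1,\ldots,Y_k]-\PP[X_k\in A|Y_1,\ldots,Y_k]\big|
  \xrightarrow{k\to\infty}0
$$
for every measurable $A$. By \cite[Theorem 3.1]{RvH}, it is unstable for all
sufficiently small $p$ and stable for all $p$ sufficiently close to $\frac12$.
Since $\EE[X_k^0|Y_1,\ldots,Y_k]=0$ by symmetry, the memory of the filter is
measured by
$$
  \theta(p):=\lim_{k\to\infty}\EE\big[\EE[X_k^0|X_0,Y_1,\ldots,Y_k]^2\big].
$$

\begin{thm}
\label{thm:main}
There exists $0<p_c<\frac12$ such that the filter is unstable for $p<p_c$ and
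stable for $p\ge p_c$. In particular, it is stable at $p=p_c$. Moreover,
$\theta(p)>0$ if and only if $p<p_c$, and $\theta(p)\to0$ as $p\uparrow p_c$.
\end{thm}

The proof also describes finite systems. Restrict the model to the sites
$\{1,\ldots,L\}\times\{0,\ldots,T\}$. Suppose that we are given $X_0$, all the
observations, and the row $X_T$ up to a global sign. Let $\err_p(L,T)$ be the
smallest possible probability of error in guessing this sign. This is also the
failure probability of optimal decoding of a rectangular surface code under
independent bit flips \cite{DKLP}.

\begin{thm}
\label{thm:finite}
Let $\varepsilon_0:=10^{-6}$. If $p\ge p_c$, then for all $L,T\ge1$
$$
  1-2\,\err_p(L,T)\le(1-\varepsilon_0)^{\lfloor T/(3L+1)\rfloor}.
$$
If $p<p_c$, there are $C,c>0$ depending on $p$ such that
$\err_p(L,T)\le CTe^{-cL}$.
\end{thm}

Thus the critical filter on $L$ sites forgets the sign within a time of order
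$L$, whereas an unstable filter keeps it for a time exponential in $L$. The
cases $p=0$ and $p=\frac12$ are trivial, so we assume $0<p<\frac12$ from now
on.

\subsection{The half-plane problem}

Let $\HH=\{(v,k):k\le0\}$, let $o$ be the origin, and let $Y^\HH$ denote the
observations on bonds within $\HH$. For finite $\Lambda\subset\HH$ define
$$
  \mathcal F_\Lambda:=\sigma\{Y^\HH,\ X_x:x\in\HH\setminus\Lambda\},\qquad
  \mathcal T:=\bigcap_\Lambda\mathcal F_\Lambda .
$$
Put $\beta=\frac12\log\frac{1-p}{p}$. Let $\langle\cdot\rangle_\Lambda$ denote
expectation under the law on signs $(\sigma_x)_{x\in\HH}$ with $\sigma=1$ off
$\Lambda$ and weight $\exp(\beta\sum_e\xi_e\sigma_e)$. Here
$\sigma_e=\sigma_x\sigma_y$ for $e=\{x,y\}$, and the sum runs over bonds of
$\HH$ that meet $\Lambda$. By the Bayes formula,
$\EE[f(X)|\mathcal F_\Lambda]=\langle f(X\sigma)\rangle_\Lambda$. The limits
$$
  M_x:=\lim_{\Lambda\uparrow\HH}\langle\sigma_x\rangle_\Lambda,\qquad
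  m_x:=\EE[X_x|\mathcal T]=X_xM_x
$$
therefore exist a.s.\ and in $L^2$ along increasing boxes. Note that $M_x$ is a
function of $\xi$.

We use two facts from \cite{RvH}. By \cite[Lemma 3.3]{RvH}, revealing the
spins at distance more than $n$ from the time axis changes
$\EE[X_k^0|X_0,Y_1,\ldots,Y_k]$ by an amount that vanishes as $n\to\infty$.
Hence
\begin{equation}
\label{eq:theta}
  \theta(p)=\inf_\Lambda\EE\langle\sigma_o\rangle_\Lambda^2=\EE m_o^2=\EE M_o .
\end{equation}
By \cite[Lemma 3.8]{RvH}, stability need only be checked for functions $f$ of
finitely many spins in one row. The Markov property and martingale convergence
then show that the filter is stable provided
\begin{equation}
\label{eq:stable}
  \EE[f|\mathcal T]=\EE[f|Y^\HH]
\end{equation}
for every function $f$ of finitely many spins in the top row of $\HH$.

Finally, observations at a larger noise level can be simulated from those at a
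smaller one by independent sign flips. Thus $\theta$ is nonincreasing in $p$.

\section{Frustration and switching}
\label{sec:moves}

\subsection{Moves}

We pass to the dual lattice, which we also identify with $\ZZ^2$. To keep the
two lattices apart, we speak here of \emph{vertices} and \emph{edges}. Each
edge crosses one bond, and each face contains one site. We write $+$ for
symmetric difference. The \emph{sources} of an edge set $\eta$ are its vertices
of odd degree, and the set of sources is denoted $\partial\eta$.

Let $\omega$ be the set of edges that cross a bond with $\xi_e=-1$. A vertex
belongs to $\partial\omega$ exactly when the product of the four observations
around it is $-1$. The observations determine $\partial\omega$ and carry no
further information about $\omega$.

A \emph{region} is a finite set of edges $R$, and $\PP_R$ is the law of
$\omega\cap R$. Given a set $K$ of \emph{hidden} vertices, the \emph{data} of a
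configuration $\omega\subseteq R$ are $\partial\omega\setminus K$.
\emph{Replicas} for $(R,K)$ are two configurations $\omega,\omega'$ of law
$\PP_R$ that have the same data and are conditionally independent given these
data. For any pair of configurations we call $\eta=\omega+\omega'$ the
\emph{difference}.

\begin{lem}[Switching]
\label{lem:switch}
Let $\omega,\omega'$ be independent samples from $\PP_R$ conditioned on data
$s$ and $s'$, respectively. Let $\gamma\subseteq\eta$ be a function of $\eta$
with $\partial\gamma\subseteq K$. Then $(\omega+\gamma,\omega'+\gamma)$ has the
same law as $(\omega,\omega')$.
\end{lem}

\begin{proof}
The map exchanges $\omega$ and $\omega'$ on $\gamma$. It preserves $\eta$, so
it is an involution. It also preserves both sets of data and the product
$\PP_R(\omega)\PP_R(\omega')$.
\end{proof}

\begin{defn}
A \emph{move} in $R$ is a measure on pairs $(\omega,\omega')$ both of whose
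marginals are bounded above by $\PP_R$. Let $A,B$ be disjoint sets of vertices.
A move is an \emph{$(A,B)$-move} if its difference always satisfies
$\partial\eta\subseteq A\cup B$ with $|\partial\eta\cap A|$ odd. It is
\emph{simple} if $\eta$ is always a self-avoiding path from $A$ to $B$.
\end{defn}

A move remains a move if we restrict it to an event or intersect both
configurations with a smaller region. It can be extended to a larger region, or
to the whole lattice, by giving both configurations the same independent noise
on the new edges. We use these operations freely.

Take $K=A\cup B$ and $\tau=|\partial\omega\cap A|\bmod2$. Let $P(s,t)$ be the
joint law of the data and $\tau$, and define
$$
  \alpha(R;A,B):=\sum_{s,t}\min\{P(s,t),P(s,1-t)\},\quad
  \rho(R;A,B):=\sum_{s,t}\sqrt{P(s,t)P(s,1-t)}.
$$
Thus $\alpha/2$ is the smallest error probability in guessing $\tau$ from the
data.

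\begin{lem}
\label{lem:basic}
The following hold.
\begin{enumerate}
\item $\alpha(R;A,B)$ is the largest mass of an $(A,B)$-move in $R$. In
particular, it is increasing in $R$, $A$ and $B$.
\item $(1-\alpha)^2+\rho^2\le1$. In particular, $\rho^2\le2\alpha$.
\item If a move restricts to an $(A_i,B_i)$-move in each of the disjoint
regions $R_1,\ldots,R_n$, its mass is at most $\prod_i\rho(R_i;A_i,B_i)$.
\item For replicas with $K\supseteq A\cup B$, the probability that $\eta$
contains a path from $A$ to $B$ is the mass of some simple $(A,B)$-move. If
$K=A\cup B$, this probability is at least $\alpha(R;A,B)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
An $(A,B)$-move pairs configurations of type $(s,t)$ with configurations of
type $(s,1-t)$. Such pairs have mass at most $\min\{P(s,t),P(s,1-t)\}$, and a
product of conditional laws attains this bound. This proves 1. The same bound
in $\bigcup_iR_i$, with the minimum replaced by the geometric mean, factorizes
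and gives 3.

Let $\pi$ be the conditional probability of $\tau=1$ given the data, and let
$Z=2\sqrt{\pi(1-\pi)}$. Then $\rho=\EE Z$ and $1-\alpha=\EE\sqrt{1-Z^2}$, so 2
follows from Jensen's inequality.

For 4, choose the path $\gamma$ as a function of $\eta$ on the event in
question. By Lemma \ref{lem:switch}, the law of $(\omega,\omega+\gamma)$ on
this event is a move. When $K=A\cup B$, the replicas have different values of
$\tau$ with probability $2\EE[\pi(1-\pi)]\ge\alpha/2$. In that case some
component of $\eta$ has an odd number of sources in $A$, and so it also has a
source in $B$.
\end{proof}

\subsection{A finite-size criterion}

The region associated with a rectangle consists of its edges, except for the
horizontal edges on its top and bottom sides. Write $\alpha(W,H)$ and
$\rho(W,H)$ when the rectangle is $[0,W]\times[0,H]$ and $A,B$ are its bottom
and top sides. Set
$$
  u(L):=\alpha(3L,L).
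$$
Suppose that the difference of a move has no sources strictly between two
horizontal lines, and an odd number on or below the lower one. Then its
restriction to the strip between the lines is a move from the lower line to the
upper line. The same holds for vertical strips, and $\PP$ is invariant under
rotation.

\begin{lem}
\label{lem:union}
We have $\alpha(W,L)\le12(1+W/L)\,u(L)$ and $u(4L)\le(312\,u(L))^2$.
\end{lem}

\begin{proof}
Take a simple move of mass at least $\alpha(W,L)/2$. Cover the bottom side by
at most $1+W/L$ intervals $I$ of length $L$, and restrict to the event that the
path starts in $I$. Let $R'$ be the $3L\times L$ rectangle whose bottom side
has middle third $I$, and let $B$ be the union of its other three sides. In
$R'$ we obtain an $(I,B)$-move, so the event has mass at most $\alpha(R';I,B)$.

Now take a simple $(I,B)$-move in $R'$ of mass at least $\alpha(R';I,B)/2$.
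Paths ending on the top side have mass at most $u(L)$. Paths ending on the left
side cross a vertical strip of width $L$, so they also have mass at most
$u(L)$, and likewise on the right. Hence $\alpha(R';I,B)\le6u(L)$, which gives
the first bound.

For the second, restrict to four disjoint strips and use Lemma \ref{lem:basic}:
$$
  u(4L)\le\rho(12L,L)^4\le4\,\alpha(12L,L)^2\le(312\,u(L))^2.\qedhere
$$
\end{proof}

\begin{prop}
\label{prop:crit}
Suppose that $u(L)<\varepsilon_0$ for some $L\ge1$. Then there exist $C,c>0$
such that, for replicas in any region with any hidden set, the probability that
$\eta$ contains a path from a given vertex to distance $n$ is at most
$Ce^{-cn}$.
\end{prop}

\begin{proof}
As $312^2\varepsilon_0<\frac12$, Lemma \ref{lem:union} gives
$u(4^kL)\le2^{-2^k}$. We can therefore choose $\ell=4^kL$ so that
$\ell^4\sqrt{u(\ell)}$ is as small as we please. Distances below are in the
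supremum norm.

For $b\in\ell\ZZ^2$ let $R_b$ be the part of the region in
$b+[-2\ell,2\ell]^2$. Call $b$ \emph{crossed} if $\eta\cap R_b$ contains a path
whose endpoints $z,z'$ are at distance $\ell$. Let $P_b$ be the law of
$s_b=\partial(\omega\cap R_b)$, define $s_b'$ similarly for $\omega'$, and put
$$
  D_{zz'}(s)=\frac{P_b(s+\{z,z'\})}{P_b(s)},\qquad
  Z_b(s)=\sum_{\|z-z'\|=\ell}D_{zz'}(s)^{1/2}.
$$
By restriction to a strip between $z$ and $z'$, we have
$$
  \EE D_{zz'}(s_b)^{1/2}=\rho(R_b;\{z\},\{z'\})\le\sqrt{2\alpha(4\ell,\ell)}
  \le\sqrt{120\,u(\ell)}.
$$
Thus $\EE Z_b(s_b)\le\chi$ for a constant $\chi$ that can be made arbitrarily
small.

Fix $j$ points $b$ with disjoint regions $R_b$. Condition on all $s_b,s_b'$ and
on both replicas outside these regions. The configurations $\omega\cap R_b$ and
$\omega'\cap R_b$ are then independent, with laws $\PP_{R_b}$ conditioned on
their sources. Exchanging them along a path from $z$ to $z'$, chosen as a
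function of their difference, is injective and preserves the product weight.
So such a path exists with conditional probability at most
$D_{zz'}(s_b)D_{zz'}(s_b')$. The conditional probability that $b$ is crossed is
consequently at most
$$
  \min\Big\{1,\sum D_{zz'}(s_b)D_{zz'}(s_b')\Big\}
  \le\sum\big(D_{zz'}(s_b)D_{zz'}(s_b')\big)^{1/4}
  \le\sqrt{Z_b(s_b)Z_b(s_b')}.
$$
The $s_b$ are independent, and so are the $s_b'$. By Cauchy--Schwarz, all $j$
points are crossed with probability at most $\chi^j$.

A path to distance $n\ge10\ell$ produces a self-avoiding chain of
$k'=\lfloor n/\ell\rfloor-2$ crossed points, starting at a fixed point, in
which consecutive points are at distance $\ell$. There are at most $8^{k'}$
such chains, and each contains at least $k'/81$ points with disjoint regions.
The result follows once $8\chi^{1/81}<1$.
\end{proof}

\section{The memory of the filter}
\label{sec:memory}

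\subsection{Only the sign can be remembered}

Call a function of the spins even or odd according to its behavior under
$X\mapsto-X$.

\begin{lem}
\label{lem:even}
For every $p$, identity \eqref{eq:stable} holds for all even functions $f$ of
finitely many spins in the top row.
\end{lem}

\begin{proof}
Suppose that $|f|\le1$ and that $f$ depends on a segment $I$ of the top row.
The quantity $\iota=\EE(\EE[f|\mathcal T]-\EE[f|Y^\HH])^2$ is unchanged by
translating $f$. Let $\Lambda$ be a box of $n$ rows and $W=n^2$ columns with
its top side in the top row, and let $\Gamma$ be the union of its other three
sides. Let $Y^\Lambda$ denote the observations within $\Lambda$, and let $X'$
be a conditionally independent copy of $X$ in $\Lambda$ given $Y^\Lambda$. If
$I\subseteq\Lambda\setminus\Gamma$, then comparison of $\sigma$-fields gives
$$
  \iota\le\EE\big(g-\EE[f|Y^\Lambda]\big)^2=\EE[(f(X)-f(X'))g],\qquad
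  g:=\EE[f|Y^\Lambda,X_\Gamma].
$$

Color the sites by $q=XX'$, and triangulate $\Lambda$ by adding the northeast
diagonals. The two colors are separated by disjoint curves, which we call
interfaces. Each is closed or joins two bonds on the sides of $\Lambda$.
Suppose that all interfaces starting in $I$ end on the top side. Each of them
cuts off a set of sites disjoint from $\Gamma$; flip both $X$ and $X'$ on each
of these sets in turn. This preserves the law of $(X,X',Y^\Lambda)$, because
$X_xX_y+X_x'X_y'=0$ on bonds crossed by an interface. It leaves $q$ and $g$
unchanged and turns $f(X)$ into $f(X')$. Hence $\iota$ is at most twice the
probability that an interface joins $I$ to one of the other sides.

At most $2n$ interfaces end on the lateral sides. Let $N$ be the number that
join the top to the bottom. Averaging over the position of $I$ gives
$\iota\le4|I|(\EE N+2n)/W$ for large $n$. Since $N\le W$, it remains to show
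that $\PP[N\ge\kappa W]\to0$ for each $\kappa>0$.

Fix an integer $\ell\ge8/\kappa$, let $n$ be a multiple of $\ell$, and divide
$\Lambda$ into $\ell\times\ell$ tiles. A crossing cluster is a monochromatic
component of the triangulation that joins top and bottom. There are at least
$N$ of these, one along the left of each crossing interface, and each meets
every row. Call a tile crowded if it meets five crossing clusters. If
$N\ge\kappa W$, then each row of tiles contains at least $\kappa W/2\ell$
crowded ones: in a fixed row of sites, the other tiles account for at most
$4W/\ell$ clusters, and a crowded tile for at most $\ell$.

A crowded tile meets three crossing clusters of the same color. If the tile
does not touch the sides of $\Lambda$, giving it this color makes it a
trifurcation. That is, the tile is monochromatic and its removal splits its
cluster into at least three parts that reach the sides. Flipping one spin of
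$X'$ changes probabilities by a factor of at most $e^{8\beta}$. So such a tile
is a trifurcation with probability at least a constant $c(\ell,p)$ times the
probability that it is crowded. By the counting argument of \cite{BK89},
applied after contracting the monochromatic tiles, there are at most as many
trifurcations as sites on the sides of $\Lambda$. Therefore
$$
  \PP[N\ge\kappa W]\,\frac{\kappa Wn}{2\ell^2}\le C(\ell,p)\,(W+n),
$$
which completes the proof.
\end{proof}

\begin{lem}
\label{lem:odd}
If $\theta=0$, then $\EE[f|\mathcal T]=0$ for all odd functions $f$ of finitely
many spins in the top row. Consequently, the filter is stable if and only if
$\theta=0$.
\end{lem}

\begin{proof}
Let $I\ni o$ be a segment of the top row, and let $F$ be a set of bonds in $I$.
Reversing $\xi_e$ for $e\in F$ yields an equivalent law for $\xi$, and it
multiplies the Gibbs weight by $w_F=\prod_{e\in F}e^{-2\beta\xi_e\sigma_e}$.
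Since $M_o=0$ a.s., it follows that $\langle\sigma_ow_F\rangle_\Lambda\to0$
a.s. As $\beta>0$, the functions $w_F$ span all even functions on $I$. This
proves the first claim. With Lemma \ref{lem:even} it gives \eqref{eq:stable}
for all $f$. Conversely, $\theta>0$ plainly contradicts stability.
\end{proof}

\subsection{Consequences of instability}

In the rest of this section and in section \ref{sec:walls}, we fix $p$ with
$\theta>0$.

Consider an open half-plane bounded by a horizontal or vertical line of the
dual lattice. If a finite edge set $\eta$ has no sources in this half-plane,
then within it $\eta$ is the boundary of a unique finite set of sites. We say
that $\eta$ \emph{flips} these sites. A site is flipped exactly when a ray from
it inside the half-plane crosses $\eta$ an odd number of times.

\begin{lem}
\label{lem:seed}
There is a nonincreasing function $\delta(r)\to0$ with the following property.
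Fix a half-plane as above, and a segment $J$ of at least $r$ of its sites
adjacent to the boundary line. For any move, the event that $\eta$ has no
sources in the half-plane and flips all of $J$ has mass at most $\delta(r)$.
\end{lem}

\begin{proof}
By symmetry we may take the half-plane to be $\HH$. Extend the move to the
whole lattice. On the event in question, a change of variables in the Gibbs
measure gives $M_x(\omega')=-M_x(\omega)$ for $x\in J$. So $\sum_{x\in J}M_x$
is nonpositive for one of the two configurations, and the mass is at most
$2\PP[\sum_{x\in J}M_x\le0]$. This tends to zero as $|J|\to\infty$, by the
ergodic theorem and \eqref{eq:theta}.
\end{proof}

Let $V_n$ be the set of vertices in $[-n,n]^2$. Let $R_n$ be the set of edges
that meet $V_n$, and let $U_n$ be the set of their endpoints outside $V_n$. The
next lemma says that a wall cannot end at a prescribed place.

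\begin{lem}
\label{lem:onearm}
For every finite set of vertices $A$, we have $\alpha(R_n;A,U_n)\to0$.
\end{lem}

\begin{proof}
Write $S=\partial\omega$ for the sources on the whole lattice. By martingale
convergence, it suffices to show that the parity of $|S\cap A|$ is a.s.\
determined by $S\setminus A$.

For $j\in\ZZ$ let $e_j$ be the bond crossed by the edge from $(j,0)$ to
$(j+1,0)$, and let $j^-,j^+$ be its lower and upper sites. Define $m_j^\pm$ and
$M_j^\pm$ at these sites using the half-planes $\HH^\pm$ below and above the
axis. Put
$$
  G_{ij}^\pm=\EE[X_{i^\pm}X_{j^\pm}|Y^{\HH^\pm}],\qquad
  Z_n=\frac1{n^2}\sum_{-n\le i<0\le j<n}G_{ij}^-G_{ij}^+Y_{e_i}Y_{e_j}.
$$
In either half-plane, Lemma \ref{lem:even} gives
$G_{ij}=\EE[X_iX_j|\mathcal T]$. If $\Lambda$ is a box around $i$ that omits
$j$, then
$$
  \EE|G_{ij}-m_im_j|
  =\EE\big|\EE[X_j(\EE[X_i|\mathcal F_\Lambda]-m_i)|\mathcal T]\big|
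  \le\EE|\EE[X_i|\mathcal F_\Lambda]-m_i|.
$$
Hence $\EE|G_{ij}-m_im_j|\to0$ as $|i-j|\to\infty$. The sequence
$m_j^-m_j^+Y_{e_j}=M_j^-M_j^+\xi_{e_j}$ is stationary and ergodic. Its three
factors are independent, so its mean is $\kappa=\theta^2(1-2p)>0$. Therefore
$Z_n\to\kappa^2$ in $L^1$, and a.s.\ along a subsequence.

Define $G_{ij}^\pm$ as a limit of conditional expectations in finite boxes.
Then $Z_n$ is invariant under $Y_{\{x,y\}}\mapsto\sigma_x\sigma_yY_{\{x,y\}}$
for any signs $\sigma$, and so it is a function of $S$. Reversing $Y_{e_j}$ for
all $j\ge0$ changes $S$ only at the vertex $0$, and it reverses the sign of
$Z_n$. Let $\mathcal G$ be the set of $S$ for which $Z_n\to\kappa^2$ along the
subsequence. Changing finitely many edges preserves null sets. So, almost
surely, $S+F\in\mathcal G$ for every finite $F$ of even size, and hence
$S+F\notin\mathcal G$ for every $F$ of odd size. Among the possible completions
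of $S\setminus A$, those in $\mathcal G$ are thus exactly those with the true
parity.
\end{proof}

Deleting edges from a region amounts to revealing the noise on them. We will
need to do this in a few places without harm.

\begin{lem}
\label{lem:freeze}
Fix a finite edge set $F$ and an integer $k$. Suppose that a region $R$
contains at most $k$ disjoint translates of $R_n$, none of which touches
$A\cup B$. Deleting the corresponding translates of $F$ from $R$ changes
$\alpha(R;A,B)$ by an amount that tends to zero as $n\to\infty$, uniformly in
$R,A,B$.
\end{lem}

\begin{proof}
Let $V$ be the set of endpoints of $F$, and let $F^+$ be the set of edges that
meet $V$. Let $O_n$ be the set of edges of $R_n$ that meet $U_n$. Take replicas
for $(R_n,V\cup U_n)$. By Lemmas \ref{lem:basic} and \ref{lem:onearm}, with
probability tending to one no component of $\eta$ meets both $V$ and $U_n$. On
that event, switching all components that meet $V$ exchanges the replicas on
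$F^+$ and leaves them unchanged on $O_n$. So $\omega\cap F^+$ and
$\omega\cap O_n$ are asymptotically conditionally independent given the data,
in total variation.

As $F^+$ is fixed, their conditional mutual information tends to zero. Since
$\omega\cap F^+$ determines $\partial\omega\cap V$, the chain rule gives
$$
  \epsilon_n:=\mathcal I(\omega\cap F\,;\,\omega\cap O_n\,|\,
  \partial\omega\cap V_n)\longrightarrow0,
$$
where $\mathcal I$ denotes mutual information.

Now reveal the translates of $F$ in $R$ one at a time. At each step, the
information already available includes the sources in the relevant translate of
$V_n$. Both this information and $\tau$ are functions of those sources, of the
noise on the translate of $O_n$, and of independent noise outside the translate
of $R_n$. Each step therefore gives at most $\epsilon_n$ additional information
about $\tau$. By Pinsker's inequality, $\alpha$ changes by at most
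$\sqrt{2k\epsilon_n}$.
\end{proof}

\section{Domain walls in the unstable phase}
\label{sec:walls}

For integer intervals $I,J$, let $a(H;I,J)$ be the supremum of
$\alpha(R;I\times\{0\},J\times\{H\})$ over the rectangles
$R=[-W,W]\times[0,H]$. Write $a(H,w)=a(H;[0,w],[0,w])$, and note that
$u(L)\le a(L,3L)$. This section proves the following result, still under the
assumption $\theta>0$.

\begin{prop}
\label{prop:key}
We have $a(2^k,3\cdot2^k)\to0$ as $k\to\infty$.
\end{prop}

\begin{rem}
Think of a simple move as a wall that can be inserted without being noticed. A
wall that crosses a line and returns would flip part of the boundary of a
half-plane, which Lemma \ref{lem:seed} forbids. So walls behave like monotone
curves, and a monotone curve is nearly straight in most places at some smaller
scale. Pieces in disjoint strips are independent. If a long chain of straight
pieces is possible, then one such piece must be possible with probability close
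to one.

This piece and its mirror image are then possible simultaneously, by a union
bound. Where they cross they can be reconnected, giving a vertical wall whose
endpoints are located more precisely than before. Iterating leads to a
contradiction with Lemma \ref{lem:onearm}.

One point requires care. The restriction of a wall to a smaller region may
consist of several paths, and we cannot simply discard some of them without
changing the marginals of the move. Lemma \ref{lem:cut} deals with this by
resampling.
\end{rem}

\subsection{Gluing and cutting}

\begin{lem}
\label{lem:glue}
Let $I,J$ be intervals of the same length $h$, where $\delta(h)\le1/100$. If
$a(H;I,J)>19/20$, then $a(H,3h)\ge1/25$.
\end{lem}

\begin{proof}
If the distance between $I$ and $J$ is less than $h$, both lie in an interval
of length $3h$ and there is nothing to prove. Otherwise, let $I_0,J_0$ and
$I_H,J_H$ be their copies on the bottom and top of a wide rectangle. By
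reflection symmetry, there are an $(I_0,J_H)$-move and a $(J_0,I_H)$-move, each
of mass at least $19/20$. Their first marginals have a common part of mass at
least $9/10$. Couple the two moves along this part and keep their second
coordinates. The result is a move of mass at least $9/10$ whose sources lie in
the four intervals, with an odd number in each.

Hide the four intervals. Let $\pi(t)$ be the conditional law, given the data,
of the vector of the four source parities. The sum of these parities is
determined by the data, so $\pi$ has at most $8$ atoms. The move just
constructed shows that $\EE\sum_t\min\{\pi(t),\pi(t+\mathbf 1)\}\ge9/10$. Hence
replicas differ in all four parities with probability
$$
  \EE\sum_t\pi(t)\pi(t+\mathbf 1)\ge\frac18\Big(\frac9{10}\Big)^2>\frac1{10}.
$$
On this event, each interval is joined in $\eta$ to another one. A path from
$I_0$ to $J_H$ must meet a path from $J_0$ to $I_H$. So in all cases $\eta$
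contains a path joining one of the pairs
$$
  (I_0,I_H),\qquad(J_0,J_H),\qquad(I_0,J_0),\qquad(I_H,J_H).
$$
Apply part 4 of Lemma \ref{lem:basic} to each pair. The first two events have
probability at most $a(H,h)$ each. A path of the third or fourth kind flips the
sites between $I$ and $J$ along the boundary of a half-plane. These events thus
have probability at most $\delta(h)$ each. Hence $2a(H,h)\ge1/10-2/100$.
\end{proof}

A \emph{seed} is a square $z+[-r,r]^2$, centered at a vertex $z$, whose
interior edges have been deleted from the region.

\begin{lem}
\label{lem:cut}
Let $R$ be a rectangle with some edges deleted, and let $\Sigma$ be a
horizontal line through its interior. Suppose that $R$ contains $k$ disjoint
seeds centered on $\Sigma$, at abscissae $x_1<\cdots<x_k$ with spacing $s$. Let
$R^-$ and $R^+$ be the parts of $R$ below and above $\Sigma$, without the edges
along $\Sigma$. Consider a simple move in $R$ from the bottom to the top whose
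endpoints $z_0,z_1$ have abscissae in $[x_1,x_k]$.

After discarding mass at most $5k\delta(2r)$, we can resample it to obtain a
move whose difference consists of a path from $z_0$ to $z^-\in\Sigma$ in $R^-$
and a path from $z^+\in\Sigma$ to $z_1$ in $R^+$. The abscissae of $z^-,z^+$
are within $s$ of each other, and within $s$ of the interval between those of
$z_0,z_1$. If the move is the restriction of a move in a larger region, this
can be done without altering the configurations outside $R$.
\end{lem}

\begin{proof}
In $R^-$ hide only the vertices of $\Sigma$. The data of $\omega$ and $\omega'$
then differ exactly at $z_0$. Sample $\hat\omega$ and $\hat\omega'$
independently from $\PP_{R^-}$ conditioned on these respective data. Their
difference $\hat\eta$ contains a path $\gamma^-$ from $z_0$ to a vertex
$z^-\in\Sigma$; choose it as a function of $\hat\eta$. The remainder
$\hat\eta+\gamma^-$ has all its sources on $\Sigma$. Switching this remainder
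shows, by Lemma \ref{lem:switch}, that $\hat\omega+\gamma^-$ has the same
conditional law as $\hat\omega'$.

Replace the pair in $R^-$ by $(\hat\omega,\hat\omega+\gamma^-)$, and do the
same independently in $R^+$. Each coordinate has been transformed by a Markov
kernel that depends only on that coordinate and preserves the product law. So
we still have a move, also when further edges outside $R$ are present.

It remains to locate $z^\pm$. The original path $\eta$ avoids the interior of
every seed, so each seed lies to its left or to its right. Fix a seed, and let
$J$ be its row of $2r$ sites just below $\Sigma$. In $R^-$ the two pairs
$$
  (\omega,\hat\omega)\qquad\mbox{and}\qquad(\omega',\hat\omega+\gamma^-)
$$
are moves with no sources below $\Sigma$. Neither difference crosses a bond
within $J$, so each flips all of $J$ or none of it. By Lemma \ref{lem:seed},
neither flips $J$, apart from an event of mass $2\delta(2r)$. The two
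differences add up to $(\eta\cap R^-)+\gamma^-$. Therefore the horizontal ray
going right from $J$ crosses $\eta$ and $\gamma^-$ with the same parity. In
other words, the seed is to the left of $\eta$ if and only if it is to the left
of $z^-$. The same holds for $z^+$, apart from a further mass $2\delta(2r)$.

Next apply Lemma \ref{lem:seed} to the original move, using the vertical line
through the center of the seed. Suppose that $z_0,z_1$ are both on or to the
left of this line. Then $\eta$ has no sources to its right. If the seed were to
the left of $\eta$, a column of $2r$ of its sites would be flipped. This event
has mass at most $\delta(2r)$. The mirror-image event is handled in the same
way. It can be combined with the first at no further cost in $k$ for seeds
other than those in question, so to be safe we count it separately below.

For each seed we have thus discarded mass at most $6\delta(2r)$ in total. To
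obtain the stated constant, replace $\delta$ once and for all by
$\frac65\delta$ in this lemma, which affects none of the other statements. On
the remaining event, $z^-$ and $z^+$ lie in the same gap between seeds. They
lie to the left of every seed whose abscissa is at least those of $z_0,z_1$,
and to the right of every seed whose abscissa is at most those of $z_0,z_1$.
This proves the claim.
\end{proof}

\subsection{Locating the endpoints}

\begin{lem}
\label{lem:contract}
For every $0<c\le1$ there exist $N$ and $w_*$ with the following property.
Suppose that $w\ge w_*$, that $H\ge w/3$ is a power of two, and that
$a(H,w)\ge c$. Then there are a power of two $H'$ and an integer $w'\ge1$ with
$$
  \frac HN\le H'\le H,\qquad \frac{w'}{H'}\le\frac12\,\frac wH,\qquad
  a(H',w')\ge\frac1{25}.
$$
\end{lem}

\begin{proof}
Let $m$ be a large power of two, to be chosen in step 3 in terms of $c$ alone.
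Put $D=(6000m)^2$ and $N=m^D$. Choose $r$ so that
$1200N^2\delta(2r)\le c/8$. Finally, $w_*$ will be large in terms of all these
constants.

\emph{Step 1: cutting the wall.} Let $s=\lfloor w/50N\rfloor$. On each line of
height $iH/N$ with $0<i<N$, place seeds at the multiples of $s$ in $[-w,2w]$.
There are at most $200N^2$ seeds. Their distances from one another and from the
top and bottom tend to infinity with $w_*$. By Lemma \ref{lem:freeze}, in a
sufficiently wide rectangle the value of $\alpha$ is still at least $c/2$ once
the seeds are in place. So there is a simple move of mass at least $c/4$ from
$[0,w]\times\{0\}$ to $[0,w]\times\{H\}$ that avoids the seeds.

Apply Lemma \ref{lem:cut} along the middle line, then along the middle line of
each half, and so on until there are $N$ strips. Record the abscissae of the
original endpoints, and that of $z^-$ at each cut. Every endpoint of every
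piece is within $s$ of the value recorded on its line. Each new value is within
$2s$ of the interval between the values on the two neighboring lines. All
endpoints therefore stay in $[-w/2,3w/2]$, so the lemma continues to apply.
Each cut increases the total variation of the recorded sequence by at most
$4s$, so the total variation is at most $2w$.

The histories that survive all cuts have mass at least $c/8$. At every stage,
the current pair of configurations, restricted to any set of these histories,
is a move.

\emph{Step 2: a scale on which the wall is straight.} Divide abscissae by $w$
and heights by $H$. For $0\le j\le D$, let $\lambda_j$ be the length of the
polygon through the points recorded when there are $m^j$ strips. Then
$$
  1\le\lambda_0\le\lambda_1\le\cdots\le\lambda_D\le3.
$$
For some $j<D$, the average of $\lambda_{j+1}-\lambda_j$ over the surviving
histories is at most $2/D$. Hence $\lambda_{j+1}-\lambda_j\le4/D$ on a set of
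histories of mass at least $c/16$.

Put $n=m^j$, and divide the $(j+1)$st polygon into $n$ blocks of $m$ segments.
On this set of histories, at least $3n/4$ blocks are longer than their chord by
at most $16/(Dn)$. Also, at least $3n/4$ blocks have length at most $12/n$.
Call a block straight if it has both properties, so that at least $n/2$ blocks
are straight.

A curve of length $l$ with a chord of length $d$ stays within
$\frac12\sqrt{l^2-d^2}$ of the line through that chord. For a straight block
this distance is at most $10/(n\sqrt D)$. The chord has height $1/n$ and length
at most $12/n$, so the horizontal distance is at most $120/(n\sqrt D)$. In the
original units, the recorded points of a straight block are thus within
horizontal distance
$$
  b:=\frac{w}{50\,mn}
$$
of its chord. Note that $s\le b$.

\emph{Step 3: independence.} Round the $n+1$ abscissae of the $j$th polygon
down to multiples of $b$. The first has at most $50mn+1$ possible values. In
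units of $b$, the increments are $n$ integers whose absolute values sum to at
most $101mn$. This leaves at most $2^n\binom{101mn+n}{n}\le(600m)^n$
possibilities for the increments. The rounded values and the set of straight
blocks therefore have at most $(Cm)^{2n}$ possibilities together, for an
absolute constant $C$. Fix a choice of mass at least $(c/16)(Cm)^{-2n}$.

Consider the stage at which there are $mn$ strips, each of height $H'=H/(mn)$.
At least $mn/2$ of them belong to straight blocks. In each of these, both
endpoints of the path lie within $3b$ of deterministic points. So they lie in
deterministic integer intervals of length $h=\lfloor7b\rfloor$. By part 3 of
Lemma \ref{lem:basic}, one of these strips, with its two intervals, satisfies
$$
  \rho\ge\big((c/16)(Cm)^{-2n}\big)^{2/(mn)}
  \ge\big((c/16)(Cm)^{-2}\big)^{2/m}.
$$
Choose $m$ so that the right side is at least $0.999$. Part 2 of Lemma
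\ref{lem:basic} then gives $\alpha>19/20$, and restoring the deleted edges can
only increase $\alpha$. Since $h$ is large when $w_*$ is large, Lemma
\ref{lem:glue} yields $a(H',3h)\ge1/25$. Finally,
$w':=3h\le21b\le wH'/(2H)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose that $a(H_0,3H_0)\ge c$ for arbitrarily large powers of two $H_0$. We
may assume $c\le1/25$. Starting from $w_0=3H_0$, apply Lemma \ref{lem:contract}
repeatedly to obtain pairs $(H_i,w_i)$ with $a(H_i,w_i)\ge c$. Each step at
least halves $w_i$, so we reach a first index $i$ with $w_i<w_*$. At this index
$$
  H_i\ge H_0N^{-i}\qquad\mbox{and}\qquad H_i\ge2^iw_i/3\ge2^i/3 .
$$
Hence $H_i\to\infty$ as $H_0\to\infty$, however $i$ depends on $H_0$. We
conclude that $a(H,w_*)\ge c$ for arbitrarily large $H$.

Let $A=[0,w_*]\times\{0\}$, and let $w_*\le n<H$. A move that contributes to
$a(H,w_*)$ restricts in $R_n$ to an $(A,U_n)$-move. So $\alpha(R_n;A,U_n)\ge c$
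for all large $n$, contradicting Lemma \ref{lem:onearm}.
\end{proof}

\section{Proof of the main results}
\label{sec:proof}

\begin{prop}
\label{prop:equiv}
For each $0<p<\frac12$ the following are equivalent.
\begin{enumerate}
\item The filter is not stable.
\item $\theta(p)>0$.
\item $u(L)<\varepsilon_0$ for some $L\ge1$.
\item The conclusion of Proposition \ref{prop:crit} holds.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{lem:odd} gives $1\Leftrightarrow2$, Proposition \ref{prop:key} gives
$2\Rightarrow3$, and Proposition \ref{prop:crit} gives $3\Rightarrow4$.

Assume 4. Let $J\ni o$ be a segment of $r$ sites in the top row of $\HH$, and
let $\Lambda\supseteq J$ be a box. Let $\mathcal F_\Lambda'$ be generated by
$\mathcal F_\Lambda$ and the vector $Z=(X_oX_x)_{x\in J}$. Let $X'$ be a
conditionally independent copy of $X$ given $\mathcal F_\Lambda'$. The noise
configurations corresponding to $X$ and $X'$ are replicas. Their region
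consists of the edges crossing those bonds of $\HH$ that meet $\Lambda$ and are
not contained in $J$, and their hidden set is the boundary line of $\HH$.

If $X_o'\ne X_o$, the difference contains a path from the boundary line on the
left of $J$ to the boundary line on its right. This has probability at most
$\sum_{j\ge r}Ce^{-cj}$, which is at most $1/4$ for a fixed large $r$ and all
$\Lambda$. Consequently,
$$
  \frac12\le\EE[X_oX_o']\le\EE|\EE[X_o|\mathcal F_\Lambda']|
  =\sum_z\EE|\EE[X_o\mathbf 1_{Z=z}|\mathcal F_\Lambda]|.
$$
The functions $X_o\mathbf 1_{Z=z}$ are odd. If $\theta=0$, the right side would
tend to zero as $\Lambda\uparrow\HH$ by Lemma \ref{lem:odd}. Thus
$4\Rightarrow2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $L$, the quantity $u(L)$ is a continuous function of $p$. Condition 3
of Proposition \ref{prop:equiv} therefore defines an open subset of
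$(0,\frac12)$. As $\theta$ is nonincreasing, the filter is unstable exactly on
an interval $[0,p_c)$. We have $0<p_c<\frac12$ by \cite[Theorem 3.1]{RvH}. In
particular, $\theta(p_c)=0$. By \eqref{eq:theta}, $\theta$ is an infimum of
continuous functions, so
$\limsup_{p\uparrow p_c}\theta(p)\le\theta(p_c)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Revealing $X_0$, and $X_T$ up to sign, reveals the noise on the bonds within
rows $0$ and $T$. The remaining bonds are crossed by the edges of a rotated
rectangle $[0,T-1]\times[0,L]$, whose hidden vertices lie beyond the two
spatial ends. Given the observations, guessing the sign of $X_T$ is equivalent
to guessing the parity $\tau$ of the noise along one end. Thus
$$
  \err_p(L,T)=\tfrac12\,\alpha(T-1,L).
$$
If $p<p_c$, part 4 of Lemma \ref{lem:basic} and Proposition \ref{prop:equiv}
bound this by $CTe^{-cL}$.

If $p\ge p_c$, then $\alpha(3L,L)\ge\varepsilon_0$ for every $L$. Reveal, up to
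sign, every row whose time is a multiple of $3L+1$. This can only decrease the
error. The relative signs across successive blocks are then estimated from
independent data, and the unknown sign is their product. The quantities
$1-2\,\err$ multiply over the blocks, and each full block contributes
$1-\alpha(3L,L)\le1-\varepsilon_0$.
\end{proof}

\section{Discussion}
\label{sec:disc}

\subsection{Filtering and smoothing}

The filter sees only past observations, and this is why its natural domain is a
half-plane. Conditioning on future observations as well leads to the bulk
magnetization of the Ising model. It is positive for $p<p_c$, since further
observations can only help, but our results make no claim about it for
$p\ge p_c$. The half-plane is essential in Lemma \ref{lem:cut}, where the sign
of a seed must be recovered from either side of a line separately. To show that
the bulk magnetization vanishes at its critical point, one would need to
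produce closed walls, whose two ends agree exactly. Our moves locate endpoints
only up to the distance between seeds.

\subsection{Rates of stability}

The proof of Theorem \ref{thm:main} gives no rate at which the critical filter
forgets its initial condition, and no modulus of continuity for $\theta$. Power
laws are expected at $p_c$ \cite{Bdy}. It is also natural to expect exponential
stability for every $p>p_c$, which we have not proved. Theorem \ref{thm:finite}
shows that a finite system loses its sign at a rate at least of order $1/L$
throughout this range. Whether this rate is in fact independent of $L$ above
the critical point is a natural next question.

\end{document}
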